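\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem*{keylem}{Key Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{agree}{Convention}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\tw}{tw}

\title[The finiteness conjecture for small knots]{Meridional tori and simplification of rectangular diagrams. Proof of the finiteness conjecture for small knots and related questions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that a link with no incompressible meridional torus has only finitely many non-destabilizable Legendrian types and only finitely many non-simplifiable rectangular diagrams. In particular, the finiteness conjecture holds for every small knot. Both finite lists are computable. For knots with no such torus, an algorithm is given that produces the complete classification of Legendrian and transversal representatives and decides Legendrian and transversal simplicity.
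\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Dynnikov~\cite{Dyn} showed that every rectangular diagram of the unknot can be made trivial by elementary moves that never increase the complexity. For other links such a simplification may stop before reaching a minimal diagram~\cite{CN,HK}. It still recognizes a link type, provided that the diagrams at which it can stop form a known finite list.

Dynnikov and Prasolov~\cite{DP1} proved that a rectangular diagram can be simplified exactly when one of the two Legendrian links associated with it can be destabilized. Thus the question becomes whether a link type has finitely many non-destabilizable Legendrian types. We refer to the affirmative answer as \emph{the finiteness conjecture}. It is stated in both forms in \cite[Conjectures 1.1 and 1.2]{DP3}, see also~\cite{DP2,ChD}. The question is also basic for Legendrian classification. Two given Legendrian links can be compared algorithmically~\cite{DP3}, but to classify all representatives of a link type one has to know where the search for new non-destabilizable ones may end.

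Colin, Giroux and Honda~\cite{CGH} proved finiteness for each fixed Thurston--Bennequin number. Without fixing this number, finiteness was known, to our knowledge, only for particular families whose Legendrian representatives had been analyzed directly. Among these are the unknot~\cite{EF}, torus knots and the figure eight knot~\cite{EH}, twist knots~\cite{ENV}, certain cables~\cite{ELT}, and connected sums of such knots~\cite{EH2}.

We prove the conjecture under a purely topological hypothesis: the link has no incompressible meridional torus. This covers all small knots, that is, knots whose complement contains no closed essential surface. The proof is effective, and it solves the Legendrian and transversal classification problems for these knots by an algorithm. For links that do have an incompressible meridional torus we make no claim.

The idea is as follows. A non-destabilizable Legendrian link with very negative Thurston--Bennequin number forces the contact structure to twist many times across a normal surface, and this surface consists of tori. The possible limits of such surfaces are measured laminations. We show that a disc compressing a leaf yields a bypass, and that one bypass can be used repeatedly along the leaf. So the limit must be essential, and then it is approximated by incompressible meridional tori.

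The normal form we use adapts the one of Colin, Giroux and Honda~\cite{CGH}, who also observed that twisting along a torus can amount to a Dehn twist. Bypasses and the imbalance principle are due to Honda~\cite{Ho}. Passing to a limit lamination in order to prove finiteness follows Li's work on Heegaard splittings~\cite{Li}, and we rely on the theory of Morgan--Shalen~\cite{MS} and Gabai--Oertel~\cite{GO}.

\begin{agree}
Links lie in $S^3$, are oriented, and have numbered components. Contact structures are positive, cooriented and tight. A number or a finite list is \emph{computable} if one algorithm finds it from a diagram of the link, for every link satisfying the stated hypothesis.
\end{agree}

\section{Rectangular diagrams and meridional tori}

We use the terminology of~\cite{DP1}. The complexity $c(R)$ of a rectangular diagram $R$ is its number of vertical edges. The diagram is \emph{non-simplifiable} if no sequence of cyclic permutations and commutations makes a destabilization applicable to it. Diagrams are considered up to combinatorial equivalence.

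\begin{defi}
A \emph{meridional torus} of a link $L$ is an embedded torus $T\subset S^3$ that is transverse to $L$ and meets it. It is \emph{compressible} if there is a disc $D\subset S^3\setminus L$ with $D\cap T=\partial D$ such that $\partial D$ bounds no disc in $T\setminus L$. Otherwise it is \emph{incompressible}.
\end{defi}

In combinatorial terms the main result is the following.

\begin{theo}\label{mainrect}
A link with no incompressible meridional torus is represented by only finitely many non-simplifiable rectangular diagrams. The list of these diagrams is computable.
\end{theo}

\begin{coro}
The conclusion holds for every small knot. In particular, it holds for all two-bridge knots and all Montesinos knots with three rational tangles.
\end{coro}

\begin{proof}
An incompressible meridional torus makes the meridian a boundary slope. By \cite[Theorem 2.0.3]{CGLS}, a knot in $S^3$ whose meridian is a boundary slope is not small. The knots listed are small by~\cite{HT,Oe}.
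\end{proof}

The list may contain non-minimal diagrams even for small knots. This happens for the Montesinos knot $10_{139}$, see~\cite{CN,HK}.

\section{Legendrian links}

\subsection{The Legendrian form of the main result}
A rectangular diagram $R$ defines a Legendrian link $L_R$. Its rotation $R^\curvearrowright$ by $\pi/2$ defines a Legendrian link of the mirror type.

\begin{theo}[{\cite[formula (2), Corollary 1, Theorem 7]{DP1}}]\label{DP}\
\begin{enumerate}
\item[(a)] $c(R)=-\tb(L_R)-\tb(L_{R^\curvearrowright})$.
\item[(b)] The link $L_R$ (respectively, $L_{R^\curvearrowright}$) destabilizes if and only if $R$ admits a type~II (respectively, type~I) elementary simplification.
\item[(c)] Any two Legendrian links of mirror types are equivalent to $L_R$ and $L_{R^\curvearrowright}$ for a single diagram $R$.
\end{enumerate}
\end{theo}

Sections~\ref{bypasses}--\ref{keyproof} are devoted to the following statement.

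\begin{theo}\label{mainleg}
Let $L$ have no incompressible meridional torus. Then there is a computable number $b(L)$ such that every Legendrian link of type $L$ with $\tb<-b(L)$ admits a destabilization.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{mainrect}]
The hypothesis also holds for the mirror image $L^*$. By Theorems~\ref{DP} and~\ref{mainleg}, a non-simplifiable diagram of $L$ has complexity at most $b(L)+b(L^*)$. For each of the finitely many diagrams within this bound, one can decide whether it represents $L$, see~\cite{Ma}, and whether it is simplifiable.
\end{proof}

\begin{coro}\label{finiteleg}
A link with no incompressible meridional torus has finitely many non-destabilizable Legendrian types, and their list is computable.
\end{coro}

\begin{proof}
Fix a Legendrian link $\Lambda^*$ of the mirror type. By Theorem~\ref{DP}, each non-destabilizable type has the form $L_R$ with $c(R)\le b(L)-\tb(\Lambda^*)$. Part~(b) detects which of these are non-destabilizable, and the algorithm of~\cite{DP3} removes repetitions.
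\end{proof}

For the unknot Theorem~\ref{mainleg} follows from~\cite{EF}. If $L$ is split, its parts inherit the hypothesis. A convex splitting sphere presents a Legendrian link of type $L$ as a split union of Legendrian links, and a destabilization of a part destabilizes the union. So from now on, until Section~\ref{applications}, \emph{the link $L$ is non-split and is not the unknot}.

\subsection{Convex surfaces}
For a Legendrian arc $\gamma$ on a surface, $\tw\gamma$ denotes the number of turns of the contact structure $\xi$ along $\gamma$ relative to the surface. Corners of piecewise smooth Legendrian curves are rounded when necessary. We need the following standard facts, see~\cite{Gi,El,Ho} and \cite[Section 1]{CGH}.
\begin{enumerate}
\item[(F1)] A Legendrian unknot has $\tb\le-1$. A convex disc has no closed dividing curves.
\item[(F2)] A surface bounded by Legendrian sides of non-positive twisting can be made convex by a small isotopy fixing its boundary. A side of twisting $-n/2$ then contains $n$ endpoints of dividing arcs.
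\item[(F3)] Any singular foliation that is divided by the dividing set, and agrees with the characteristic foliation near the boundary, becomes the characteristic foliation after an isotopy in an arbitrarily thin neighborhood of the surface. In particular, a graph can be made Legendrian in this way if each of its complementary regions meets the dividing set.
\item[(F4)] Two tight structures on a ball that agree near the boundary are isotopic relative to the boundary.
\end{enumerate}

\section{Bypasses}\label{bypasses}

\subsection{Half-discs}
\begin{defi}
A \emph{half-disc} is an embedded disc with two corners of angle less than $\pi$ and two Legendrian sides, the \emph{free side} $\alpha$ and the \emph{base} $\beta$. It is a \emph{bypass} if $\tw\alpha=0$ and $\tw\beta=-1$.
\end{defi}

The numbers $\tw\alpha$ and $\tw\beta$ lie in $\frac12\mathbb Z$ and differ by an integer. A bypass may be assumed tangent to $\xi$ along its free side.

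Suppose a bypass meets a Legendrian graph exactly in its base, which lies inside an edge. Replacing $\beta$ by $\alpha$ is a smooth isotopy that increases the twisting of this edge by one. For a link it is a Legendrian destabilization, see~\cite{EH} and \cite[Section 3]{DP1}. When the twisting of isotopic graphs is compared, framings are always carried along by the isotopy.

\begin{lemm}\label{imbalance}
There is an absolute constant $c_0$ with the following property. Let $\Delta$ be a half-disc with $\tw\beta\le-\frac32$ and $\tw\beta<\tw\alpha$. Let $Z$ be a Legendrian graph whose intersection with $\Delta\setminus\beta$ consists of $k$ transverse points, interior to $\Delta$ and to edges of $Z$.

Then any neighborhood of $\Delta$ contains a bypass $B$ with base in $\beta$ that is disjoint, apart from its base, from a Legendrian graph $Z'$. The graph $Z'$ is obtained from $Z$ by a smooth isotopy of $k$ short arcs through these points, performed in that neighborhood and away from $\beta$. The isotopy decreases the total twisting by at most $c_0k$.
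\end{lemm}

\begin{proof}
If $\tw\alpha>0$, stabilize $\alpha$ until $\tw\alpha\in\{0,-\frac12\}$. The hypotheses persist. Near each of the $k$ points make $\Delta$ coincide with a fixed model of a convex meridian disc of $Z$, having Legendrian boundary and one dividing arc. Make the rest of $\Delta$ convex by~(F2).

The base contains at least three endpoints of dividing arcs, and at least two more than $\alpha$ does. Hence there is an outermost dividing arc $g$ with both ends on $\beta$, and it is not the only dividing arc. Draw an arc $\alpha'$ parallel to $g$, just outside the region cut off by $g$ and the meridian discs that $g$ crosses. Its ends are the singular points of $\beta$ next to the ends of $g$. If one of these is a corner, $\alpha'$ initially follows $\alpha$. Join each of those meridian discs to $\alpha'$ by an arc missing the dividing set, choosing the arcs disjoint.

Apply (F3) to the complement of the meridian discs to make all these arcs Legendrian. This creates no new intersections with $Z$. Now $\alpha'$ cuts off a bypass $B$. Extending the arcs through the model discs, we join the points of $Z$ inside $B$ to $\alpha'$ by disjoint Legendrian arcs. Their twisting relative to $B$ is bounded by an absolute constant.

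Push $Z$ along each of these arcs and over $\alpha'$ by a finger move. A Legendrian arc, together with short pieces of the two Legendrian curves it joins, has arbitrarily thin neighborhoods of a standard form. In such a neighborhood the finger is determined by the twisting of the arc relative to $B$, so there are finitely many possibilities. Fix a Legendrian realization of each of them, and let $c_0$ bound the resulting loss of twisting. After a smooth adjustment of the interior of $B$ in these neighborhoods, the new graph misses $B\setminus\beta$.
\end{proof}

If near $\beta$ the half-disc is a vertical strip in the sense defined next, it is already in standard convex form there. The proof then leaves it unchanged near $\beta$.

\subsection{Layers}
\begin{defi}
A \emph{layer} over a compact surface $F$ is an embedded product $F\times[-1,1]$ with Legendrian fibers. We identify $F$ with $F\times\{0\}$. Arcs and surfaces made of segments of fibers are called \emph{vertical}.
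\end{defi}

At each point of a layer the contact plane projects to an oriented line tangent to $F$. This line turns monotonically along each fiber, and we orient $F$ so that it turns counterclockwise in the upward direction. The amount of turning is the \emph{angle} of a vertical segment. A segment of angle $a$ has twisting $-a/2\pi$ relative to a vertical strip. The \emph{height} of a point is the signed angle from $F$ to it.

A \emph{lift} of an immersed path in $F$ is a curve over it along which the projected line points in the direction of the path. A lift is determined by its initial point, and it can be continued until it reaches the top or the bottom of the layer. It is Legendrian, and $\xi$ is tangent along it to the vertical surface over the path.

The increment of height along a lift equals the turning of the path relative to the line field on $F$. For an oriented closed curve this increment is $2\pi m$, where $m$ is an integer called the \emph{degree}. The line field has no singularities, so a curve bounding a disc on its left has degree one.

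In the next lemma we assume that the layer is thick enough for the lifts used, started at height less than $2\pi$ in absolute value, to exist.

\begin{lemm}\label{lasso}
Let $\gamma\subset F$ be a simple closed curve, and let $D$ be a disc that meets the layer only in $\partial D=\gamma\times\{-1\}$. Let $\sigma\subset F$ be an embedded arc from a point $q$ to $\gamma$ that meets $\gamma$ only at its end.

Then the degree of $\gamma$ is non-zero. Orient $\gamma$ so that its degree $m$ is positive. There is a half-disc $\Delta$ with base in the fiber over $q$ such that
$$|\tw\alpha|=\tfrac12,\qquad
\tw\beta=\begin{cases}-m-\frac12&\text{if $\sigma$ is on the left of $\gamma$,}\\
-m+\frac12&\text{if $\sigma$ is on the right of $\gamma$.}\end{cases}$$
It coincides with $D$ outside a small neighborhood of $(\gamma\cup\sigma)\times[-1,1]$, and it is vertical near its base.
\end{lemm}

\begin{proof}
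If the degree is zero, the lift of $\gamma$ is closed. The vertical annulus under it, together with $D$, is a disc showing that the lift is an unknot with $\tb=0$. This contradicts~(F1).

Deform $\gamma$, and $D$ with it, so that $\gamma$ has a small cusp at the end $p$ of $\sigma$, pointing along $\sigma$. Consider the immersed path that runs from $q$ to $p$, then around $\gamma$, and then back to $q$. Let $\alpha$ be its lift. The contributions to the height of the two passages along $\sigma$ cancel. Entering and leaving $\gamma$ adds two quarter turns, both to the left if $\sigma$ is on the left and both to the right otherwise. So the ends of $\alpha$ bound a vertical segment $\beta$ of angle $2\pi m\pm\pi$.

Let $\Delta$ be the union of $D$, the vertical surface over $\gamma$ lying under $\alpha$, and the vertical strip over $\sigma$ between the two passages of $\alpha$. This is an embedded disc, which we smooth keeping its boundary fixed. The formula for $\tw\beta$ is immediate.

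To find $\tw\alpha$, push $\alpha$ into $\Delta$. The push-off is vertical except near the first passage over $p$. There it goes from above $\alpha$ to below $\alpha$ through the sheet over the returning branch of the cusp. That sheet lies on one side of the vertical surface over the outgoing path, so the push-off makes one half turn around $\alpha$. The vertical direction lies in $\xi$, and hence $|\tw\alpha|=\frac12$.
\end{proof}

Thus $\Delta$ satisfies the inequalities of Lemma~\ref{imbalance} unless $m=1$ and $\sigma$ is on the right.

\section{Normal form and the Key Lemma}\label{normalform}

\subsection{Reduced contact structures}
We keep $L$ fixed and vary the contact structure. Choose a triangulation of $S^3$ with $L$ in its $1$-skeleton, and small disjoint balls $O_v$ around its vertices. Cut the corners off each face by arcs in these balls, all with distinct endpoints. This leaves a hexagon in each face.

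Let $Y$ be the graph formed by $L$ and the boundaries of the hexagons. Each edge of the triangulation contains exactly one edge of $Y$ that leaves the balls. We call such edges \emph{long} and the others \emph{short}. Long edges outside $L$ are called \emph{auxiliary}.

Embed each $O_v$ in the standard contact $\mathbb R^3$ so that $Y\cap O_v$ becomes Legendrian and $L\cap O_v$, if non-empty, becomes a straight segment. We may stabilize the edges outside $L$ and twist the embedding around $L$. In this way we arrange that each short edge has twisting at most $-1$ relative to every hexagon containing it. For $v\in L$ the short edge through $v$ lies in no hexagon, and we give it a large positive twisting relative to a fixed framing.

A tight contact structure on $S^3$ is \emph{admissible} if $Y$ is Legendrian, the short edges have the twisting just fixed, and each long edge has twisting at most $-1$ relative to every adjacent hexagon.

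Every Legendrian link $\Lambda$ of type $L$ is isomorphic to $(S^3,\xi,L)$ for an admissible $\xi$. Indeed, shrink the models by contact dilations and place them in the standard $S^3$, along $\Lambda$ when $v\in L$. Extend these embeddings to a diffeomorphism taking $L$ to $\Lambda$, make the images of the auxiliary edges Legendrian, and stabilize them. The Thurston--Bennequin number of each component has an upper bound depending only on $L$. So, if the positive twisting above was chosen large enough, the total twisting of the long edges in each component is very negative. Full rotations of the balls around $L$ distribute it among these edges.

For a long edge $e$, let $a_e$ be $-2\pi$ times its twisting relative to a chosen adjacent hexagon. Put $W(\xi)=\sum_ea_e$. These numbers are positive and range over a discrete set.

\begin{defi}
An admissible structure $\xi$ is \emph{reduced} if the Legendrian link $(S^3,\xi,L)$ is non-destabilizable and $\xi$ minimizes $W$ among admissible structures representing this Legendrian type.
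\end{defi}

\begin{agree}
We write $O(1)$ for quantities bounded in terms of the triangulation, the framings and the twisting fixed above. All such bounds come from finite counts and are computable.
\end{agree}

We have $-2\pi\tb\le W+O(1)$, so it suffices to bound $W$ for reduced structures. A reduced structure has the following property.
\begin{enumerate}
\item[$(*)$] No long edge with $a_e>8\pi$ contains in its interior the base of a bypass that is otherwise disjoint from $Y$.
\end{enumerate}
For an edge of $L$ such a bypass would destabilize the link. For an auxiliary edge it would decrease $W$.

\subsection{Fibered structures}
Choose one type of normal quadrilateral in each tetrahedron. There are finitely many choices, and we treat them separately. Let $\mathcal C$ be the cone of non-negative real solutions of the normal matching equations in the triangle types and the chosen quadrilateral types.

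Fix a system of \emph{handles}, each a product of a disc and an interval, lying outside the balls $O_v$:
\begin{itemize}
\item a \emph{tube} around each long edge, with that edge as a fiber;
\item a \emph{slab} for each type of normal arc, obtained by thickening a band of parallel arcs;
\item a \emph{prism} for each of our types of normal disc, filled by parallel discs.
\end{itemize}
They are attached to each other fiberwise along their sides, in the order in which normal discs are stacked. A vector $x\in\mathcal C$ assigns to each handle $H$ an interval $[0,x_H]$, where $x_H$ is the weight of the corresponding edge, arc or disc. For adjacent handles the stacking gives an isometric inclusion of one interval into the other, whose offset is linear in $x$.

Let $|x|$ be the sum of $x_H$ over the tubes. Let $N(x)$ be the union of all tubes and of the other handles with $x_H>0$.

\begin{defi}
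A contact structure is \emph{fibered with weight $x$} if the fibers of $N(x)$ are Legendrian and the following holds. On each handle $H$ the direction of the projected contact plane is given, up to sign and an additive constant, by a real function $\theta_H$. This function is $O(1)$ on the bottom of $H$ and $x_H+O(1)$ on the top. The functions of adjacent handles agree up to $O(1)$ under the inclusions of intervals.
\end{defi}

\begin{prop}\label{fibered}
After an isotopy preserving $Y$, a reduced structure is fibered with some weight $x\in\mathcal C$, for a suitable choice of quadrilateral types, and $|x|=W+O(1)$.
\end{prop}

\begin{proof}
\emph{Faces.} Make $\xi$ turn monotonically along the sides of the hexagons, and make the hexagons convex. Disregard the $O(1)$ dividing arcs that have an end on a short edge, on a long edge with $a_e\le8\pi$, or within angle $2\pi$ of an end of a long edge. A remaining arc cannot have both ends on one long edge, because an outermost arc under it would give a bypass by~(F3), contrary to~$(*)$.

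So the remaining arcs in a face form three parallel families, one around each vertex. By (F3) we may assume that each family, apart from $O(1)$ arcs, lies in a rectangle foliated by Legendrian segments parallel to the two long edges, with singular lines as its top and bottom. Count endpoints in a face with long edges $e,e',e''$. The rectangle between $e$ and $e'$ has angle
$$\tfrac12(a_e+a_{e'}-a_{e''})+O(1),$$
and on both edges it starts within $O(1)$ of their ends near the common vertex. In particular, the displayed half-sum is at least $-O(1)$.

Extend the tangent lines of these segments and of the long edges to a Legendrian line field nearby. This gives thin tubes and slabs with Legendrian fibers, whose bases we identify with the standard ones by rescaling. Their functions $\theta_H$ agree up to $O(1)$ with the angle measured along the long edges.

\emph{Boundaries of tetrahedra.} Number the vertices of a tetrahedron so that
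$$a_{12}+a_{34}\ge a_{13}+a_{24}\ge a_{14}+a_{23},$$
and let $4d$ be the difference between the first two sums. We claim that $d=O(1)$.

Put $u=\frac12(a_{12}+a_{13}-a_{23})$. Start on the edge $12$ at angle $u-d$ from vertex $1$. Cross at a constant level, in turn, the rectangles around $1$ in the face $123$, around $3$ in $134$, around $3$ in $234$, and around $2$ in $123$. By the formula above, the path stays at angle at least $d-O(1)$ from the top and the bottom of each rectangle. It returns to the edge $12$ at angle $u+d$ from vertex $1$.

Suppose $d$ is large. Push the interior of this path slightly into the tetrahedron and take its lift $\alpha$. Together with a segment $\beta$ of the edge $12$, it bounds a half-disc in the tetrahedron with
$$\tw\alpha=O(1),\qquad\tw\beta=-d/\pi+O(1).$$
Lemma~\ref{imbalance} with $k=0$ contradicts $(*)$. This proves the claim.

Thus, up to $O(1)$, the numbers $a_{ij}$ are the edge weights of a non-negative combination of four triangles and one quadrilateral. The quadrilateral misses the edges $14$ and $23$ and has coefficient $\frac12(a_{13}+a_{24}-a_{14}-a_{23})$. The coefficient of a triangle is the least angle of the three rectangles around its vertex. Accordingly, after discarding strips of angle $O(1)$, the rectangles split into at most five annuli on the boundary of the tetrahedron. We also discard the annuli whose angle is below a suitable bound $O(1)$.

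\emph{Prisms.} Each remaining annulus is the vertical surface over the core of an annulus $F$ in a layer made of parts of tubes and slabs. Let $\gamma\subset F$ be the core pushed into the tetrahedron. It bounds a disc there, disjoint from $Y$. Apply Lemma~\ref{lasso} with $q$ on a long edge. By Lemma~\ref{imbalance} and $(*)$, the degree of $\gamma$ is one and $q$ is on the right.

This is the degree that $\gamma$ has as the boundary of a disc $E$, the base of the prism. So a neighborhood of the vertical annulus $A$ over $\gamma$ has a fiber-preserving contact embedding in the model
$$\bigl(\mathbb R^2\times\mathbb R,\ \ker(\sin\theta\,dp_1-\cos\theta\,dp_2)\bigr),$$
with $A$ going to $\partial E\times\mathbb R$.

Near each end of $A$, close up a lift of $\gamma$ by a vertical segment. After rounding the corners and adjusting $A$, we get two Legendrian unknots with $\tb=-1$. Span them by disjoint convex discs on the inner side of $A$, both in the model and in the tetrahedron, with matching germs along the boundary. In the model choose discs on which $\theta$ varies by $O(1)$. Each disc has one dividing arc, so by (F3) we can match their characteristic foliations. By (F4) the contact embedding extends over the ball between them. This gives a prism with Legendrian fibers and loses angle $O(1)$. The prisms for different annuli can be chosen disjoint, and we trim the tubes and slabs to fit.

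The angles of the prisms satisfy the matching equations up to $O(1)$. By Hoffman's error bound for linear systems~\cite{Hof}, they differ by $O(1)$ from a vector $x\in\mathcal C$ that vanishes on the types for which no prism was built. Drop the slabs and prisms with $x_H=0$, and move the remaining handles to their standard positions.
\end{proof}

Every normal surface whose disc types occur in $x$ can be placed in $N(x)$ transversely to the fibers. Then $\xi$ cuts out a line field on it, so its components are tori.

Let $\mathcal X$ be the union of those faces of the polytope $\{y\in\mathcal C:|y|=1\}$ on which the Euler characteristic, a linear function, vanishes identically. The set $\mathcal X$ is compact and computable. We have shown that $x/|x|\in\mathcal X$ whenever $x\ne0$.

\subsection{Reductions}
A \emph{sheet} is a compact orientable surface $F$, possibly disconnected, that is transverse to the fibers and is a finite union of full cross-sections of handles. These cross-sections are its \emph{plaques}.

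\begin{defi}
Let $y\in\mathcal X$ and $\eta>0$. An \emph{$\eta$-placement} of $F$ for $y$ assigns to each plaque $P$ in a handle $H$ a level $s(P)\in[0,y_H]$ so that:
\begin{enumerate}
\item in each handle the levels are ordered as the plaques are, and they are more than $\eta$ away from each other and from the ends of the interval;
\item the levels of adjacent plaques differ by less than $\eta^2$ under the inclusions of intervals.
\end{enumerate}
\end{defi}

\begin{defi}
A \emph{reduction} is a sheet $F$ with data of one of three types.
\begin{enumerate}
\item[(R1)] The sheet is connected. We are given a simple closed curve $\gamma\subset F\setminus Y$ and a disc $D$ with $D\cap F=\partial D=\gamma$. The disc misses $L$ and the balls $O_v$, and it meets $Y$ transversely in $k$ points. On each side of $\gamma$ we are given an embedded arc in $F$ that starts on $\gamma$, does not return to it, and passes either through a point of $L$ or through more than $c_0k$ points of $Y$. If $\gamma$ bounds a disc in $F$, only the arc inside this disc is required.
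\item[(R2)] The sheet is a torus disjoint from $L$.
\item[(R3)] We are given a diffeomorphism $\varphi$ of $S^3$ that is the identity near $L$ and on the balls $O_v$. Outside these balls, each long edge of $\varphi(Y)$ is a concatenation of paths in $F$ and vertical segments.
\end{enumerate}
An \emph{$\eta$-placement of a reduction} is an $\eta$-placement of its sheet. For type (R3) we require in addition that the total length of the vertical segments, measured by the levels of their ends, be less than $1-\eta$.
\end{defi}

A reduction is specified up to isotopy by finite piecewise linear data, so reductions can be enumerated.

\begin{prop}\label{exclude}
From a reduction one can compute a constant $C$ with the following property. Let $\xi$ be reduced and fibered with weight $x$ as in Proposition~\ref{fibered}. If $\eta<1/C$ and $\eta^2|x|>C$, then the reduction has no $\eta$-placement for $x/|x|$.
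\end{prop}

\begin{proof}
Suppose a placement exists, and put $w=|x|$. In this proof the constants in $O(\cdot)$ may also depend, computably, on the reduction. We take $C$ large compared with them.

Move $F$ along the fibers so that $|\theta_H-ws(P)|<3\eta^2w$ on each plaque $P$. To do this, place the plaques in the tubes at their levels, and then interpolate over the slabs and the prisms. The motion extends to an isotopy preserving $Y$, which carries along the other data.

Now $F$ is the middle of a layer whose fibers have angle $\eta w/4$ on each side of $F$. The layer meets $Y$ in the fibers over $F\cap Y$. Along the lift of any path occurring in the data, the height varies by $O(\eta^2w)$. So all these lifts exist.

\emph{Type} (R1). Choose the upward direction so that $D$ approaches $F$ from below. Stretching along the fibers, we may assume that $D$ meets the layer in $\gamma\times[-1,0]$. By Lemma~\ref{lasso} we can orient $\gamma$ so that its degree is positive. One of the given arcs lies on its left. This remains true when $\gamma$ bounds a disc in $F$, because that disc is then on the left.

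Suppose this arc meets $L$, and let $q$ be the first point where it does. Lemma~\ref{lasso} gives a half-disc that meets $L$ only in its base. By Lemma~\ref{imbalance} with $Z=L$ and $k=0$, the link destabilizes. This is a contradiction.

Otherwise the arc passes through $n>c_0k$ points of auxiliary edges. Take $q$ on the arc before the first of them, and apply Lemma~\ref{lasso} and then Lemma~\ref{imbalance} with $Z=Y$. At the cost of at most $c_0k$ units of twisting on auxiliary edges, we obtain a bypass that is disjoint from the graph and has its base over $q$.

Extend this bypass by the vertical strip of angle $2\pi$ between two lifts of the rest of the arc. We get a disc $B$ that is tangent to $\xi$ along its free side and meets the graph in $n$ vertical segments. The first segment cuts off a bypass from $B$. Replace the segment by the free side of this bypass. Then push the new arc slightly off $B$ by a Reeb flow, cut off along the adjacent vertical parts of the edge. This is possible because the Reeb field is transverse to $B$ along the free side. Now $B$ meets the graph in the other $n-1$ segments only, and we repeat the operation.

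The total twisting increases by at least $n-c_0k>0$, while $L$ and the short edges are untouched. Each edge crossing $F$ had angle at least $\eta w/2-O(1)$, so admissibility is preserved. This contradicts the minimality of $W$.

\emph{Type} (R2). Identify $F$ with $\mathbb R^2/\mathbb Z^2$. Write the direction of the projected contact plane as $\theta=h+\kappa(p)+\mathrm{const}$. Here $\kappa$ is linear with $\kappa(\mathbb Z^2)\subset2\pi\mathbb Z$, and $h$ is a real function on the layer that vanishes somewhere on $F$. The coefficients of $\kappa$ and the values of $h$ on $F$ are $O(\eta^2w)$. So in the coordinates $(p,h)$ the layer contains the region $|h|\le h_0=\eta w/8$, with contact form $\sin\theta\,dp_1-\cos\theta\,dp_2$.

If $\kappa=0$, some torus $h=\mathrm{const}$ is foliated by Legendrian curves of a slope that compresses in $S^3$. They are unknots with $\tb=0$, which is impossible. Hence there is $a\in\mathbb Z^2$ with $0<\kappa(a)=O(\eta^2w)$.

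The flow $(p,h)\mapsto(p+ta,h-t\kappa(a))$ preserves the contact form. Cut off its Hamiltonian near $h=-h_0$. The time-one map is a contactomorphism
$$\psi\colon\{-h_0\le h\le h_0\}\to\{-h_0\le h\le h_0-\kappa(a)\}$$
that is the identity near the bottom and a vertical translation near the top. Let $\psi'$ be a diffeomorphism between the same regions that preserves $p$ and equals $\psi$ near the boundary. Then $(\psi')^{-1}\psi$ extends by the identity to $S^3$ and fixes $L$. It takes $\xi$ to an admissible structure in which every fiber of the layer has lost angle $\kappa(a)$. Since $F$ meets $Y$, this decreases $W$.

\emph{Type} (R3). In $\varphi(Y)$, replace each path in $F$ by its lift and adjust the adjacent vertical segments. This is an isotopy along the fibers of the layer, and it produces a Legendrian graph. The lifts contribute $O(1)$ to its twisting. The vertical segments have total angle at most $(1-\eta)w+O(\eta^2w)$. After $O(1)$ stabilizations of auxiliary edges, if they are needed for admissibility, the pull-back of $\xi$ is admissible and has smaller $W$. This is again a contradiction.
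\end{proof}

\subsection{The Key Lemma and the main theorem}
The remaining step involves no contact geometry.

\begin{keylem}
Let $L$ have no incompressible meridional torus. For each $y\in\mathcal X$ there is a reduction that has an $\eta$-placement for $y$ for all sufficiently small $\eta>0$.
\end{keylem}

\begin{proof}[Proof of Theorem~\ref{mainleg}]
Consider all pairs consisting of a reduction and a rational number $\eta\in(0,1/C)$, where $C$ is given by Proposition~\ref{exclude}. For each pair, the vectors for which an $\eta$-placement exists form an open subset of $\mathcal X$. By the Key Lemma these sets cover $\mathcal X$, so finitely many of them do.

The sets are described by linear inequalities with rational coefficients. Hence one can decide whether a finite family of them covers $\mathcal X$, and enumeration finds such a family. Let $w_0$ be the maximum of $C/\eta^2$ over this family, and over all choices of quadrilateral types. By Propositions~\ref{fibered} and~\ref{exclude}, every reduced structure has $W\le w_0+O(1)$. This gives the bound $b(L)$.
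\end{proof}

\section{Proof of the Key Lemma}\label{keyproof}

The argument has four parts.
\begin{itemize}
\item We realize $y$ by a measured lamination. A closed leaf gives a reduction of type (R1) or (R2).
\item Otherwise we choose a minimal sublamination $\mu$. A compressing disc or a monogon for $\mu$ gives a reduction of type (R1).
\item If there is neither, $\mu$ is essential in a suitable sense. It then misses $L$, since otherwise it would be approximated by incompressible meridional tori.
\item In that last case $\mu$ is the product of a circle and a lamination of a surface. A diffeomorphism of the surface gives a reduction of type (R3).
\end{itemize}

\subsection{Measured laminations}
We recall some standard facts from~\cite{MS,GO}, see also~\cite{Li}.

The vector $y$ defines a non-empty lamination $\lambda$ in the interior of $N(y)$, transverse to the fibers. It has an invariant transverse measure without atoms, of mass $y_H$ in each handle $H$. We split it along its one-sided leaves, so that all leaves are two-sided. It is a finite disjoint union of families of parallel closed leaves and of \emph{exceptional minimal} laminations, in which every leaf is non-compact and dense.

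Call a leaf \emph{regular} if leaves accumulate on it from both sides. Every compact piece of a leaf has parallel copies in regular leaves arbitrarily close to it. A sheet contained in regular leaves has an $\eta$-placement for all small $\eta$: take as the level of a plaque the measure below it.

Let $\mu\subset\lambda$ be exceptional minimal. Split a branched surface carrying $\mu$ further and further along $\mu$, and choose positive integer weights on each splitting. This gives closed normal surfaces $S_j$ that converge to $\mu$ together with their tangent planes. Every compact piece of a leaf can be moved along the fibers into $S_j$ for large $j$. The surfaces $S_j$ meet the same long edges as $\mu$. Since $y\in\mathcal X$, their components are tori.

It follows that the leaves of $\mu$ are planar. Indeed, a compact piece of positive genus would have a disjoint parallel copy in the same leaf. The leaf would then contain a connected compact piece of genus at least two, which does not embed in a torus.

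Let $V$ be the completion of $S^3\setminus\mu$ in the path metric. Its boundary consists of leaves. We have $V=K\cup J$, where $K$ is compact and contains the balls $O_v$, and $J$ is a vertical interval bundle whose base has no compact components. The intersection $K\cap J$ consists of finitely many vertical annuli. One can enlarge $K$ to contain any given compact subset of $V$.

A lamination without compact leaves in a closed orientable $3$-manifold is \emph{essential} if its completed complement is irreducible and has incompressible and end-incompressible boundary. We use the following results of Gabai and Oertel~\cite{GO}. The sphere $S^3$ contains no essential lamination. The leaves of an essential lamination are $\pi_1$-injective. An essential lamination is fully carried by a branched surface such that every closed surface fully carried by it has $\pi_1$-injective components.

\subsection{Closed leaves}
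First note that a disc disjoint from $L$, with boundary on $\lambda$, can always be pushed off the balls $O_v$ by a radial isotopy preserving $L$. We do this without further mention.

Suppose $\lambda$ has a closed leaf. Then it has a regular closed leaf $T$, which is a torus. If $T$ misses $L$, it is a reduction of type (R2).

Otherwise $T$ has a compressing disc $D\subset S^3\setminus L$ by hypothesis. If $\partial D$ bounds a disc in $T$, that disc contains a point of $L$. If it does not, then $\partial D$ is non-separating in $T$, and a point of $L$ can be reached from either side. In both cases we have a reduction of type (R1).

From now on we fix an exceptional minimal sublamination $\mu\subset\lambda$.

\subsection{Compressing discs and monogons}
A \emph{compressing disc} for $\mu$ is a properly embedded disc in $V\setminus L$ whose boundary bounds no disc in $\partial V\setminus L$. A \emph{monogon} is a properly embedded disc in $K\setminus L$, for some choice of $K$, whose boundary consists of one fiber of $K\cap J$ and an arc in $\partial V$.

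\begin{lemm}\label{inessential}
If $\mu$ has a compressing disc or a monogon, there is a reduction of type (R1) whose sheet lies in a regular leaf.
\end{lemm}

\begin{proof}
It is enough to find the data in a leaf of $\partial V$. We can then pass to a parallel copy of the sheet in a regular leaf and extend the disc by a vertical annulus.

Let $D$ be a compressing disc. If $\partial D$ bounds a disc in its leaf, that disc contains a point of $L$. Otherwise both sides of $\partial D$ in the leaf are non-compact, because the leaf is planar. Each side then contains infinitely many plaques, and hence infinitely many points of $Y$. In either case the required arcs exist.

Now take a monogon, meeting $Y$ transversely in $k$ points. The adjacent component of $J$ is non-compact, so infinitely many of its fibers lie in $Y$. Extend the monogon by the part of $J$ over an embedded arc that passes through more than $2c_0k$ of these fibers. The frontier in $V$ of a thin neighborhood of the extended monogon is a disc $D$. It misses $L$ and meets $Y$ in $2k$ points. Its boundary bounds a disc in $\partial V$ containing the ends of all the chosen fibers. An arc through these points completes the data.
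\end{proof}

\subsection{The essential case}
Let $Q$ be a torus with one hole. Remove a thin tubular neighborhood of $L$ that meets $\mu$ in meridian discs. Replace each of its components by $Q\times S^1$, gluing the curves $\partial Q\times\{\mathrm{pt}\}$ to meridians. This gives a closed manifold $M$. Replacing the meridian discs by copies of $Q$, we obtain from $\mu$ and $S_j$ a lamination $\mu'$ and closed surfaces $S_j'$ in $M$. Let $V'$ be the completed complement of $\mu'$.

\begin{lemm}\label{essential}
If $\mu$ has no compressing disc and no monogon, then $\mu'$ is essential in $M$.
\end{lemm}

\begin{proof}
Assume first that $V\setminus L$ is irreducible. Let $K^\circ$ be $K$ with the neighborhood of $L$ removed. Then $V'$ is obtained from $K^\circ$ by attaching the following pieces:
\begin{itemize}
\item the bundle $J$, with copies of $Q\times I$ inserted, along annuli;
\item a copy of $Q\times I$ for each arc of $L\cap K$, along an annulus;
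\item a copy of $Q\times S^1$ for each component of $L$ inside $K$, along a torus.
\end{itemize}
The tori are incompressible, because $L$ is non-split and is not the unknot. The annuli around arcs of $L$ are incompressible, because their cores are meridians. If an annulus of $K\cap J$ compresses in $K^\circ$, its boundary curves bound discs in $\partial V\setminus L$. By irreducibility the adjacent component of $K^\circ$ is then $D^2\times I$, and we add it to the interval bundle. The remaining annuli are incompressible on both sides.

No disc in $K^\circ$ has boundary crossing the annuli in exactly one spanning arc. At an annulus of $K\cap J$ such a disc would be a monogon. At an annulus around an arc of $L$, the frontier of a neighborhood of the disc and the arc would be a compressing disc. There is no such disc in an interval bundle either.

Take a sphere, a boundary-compressing disc with its entire boundary in $\partial V'$, or an end-compressing disc in $V'$. Suppose it is essential, and minimize its intersection with the annuli and tori. The usual surgeries remove circles and non-spanning arcs. An outermost spanning arc is excluded by the previous paragraph. So the surface lies in $K^\circ$, in $Q\times S^1$, or in an interval bundle, and in each of these it is inessential. Thus $\mu'$ is essential.

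Suppose now that $V\setminus L$ is reducible. Since $L$ is non-split and $\mu$ is connected, $L$ lies in a ball disjoint from $\mu$, and we may assume that this ball is in $K$. Apply the argument above to the empty link. Since $V$ is irreducible and $\mu$ is not essential in $S^3$, there is a compressing disc or a monogon for the empty link. Pushing it off the ball gives one for $L$, contrary to the hypothesis.
\end{proof}

By Lemmas~\ref{inessential} and~\ref{essential} we may assume that $\mu'$ is essential. Take a branched surface for $\mu'$ as in the theorem of Gabai and Oertel. For large $j$ the surface $S_j'$ lies in its fibered neighborhood, is transverse to the fibers, and meets all of them. So the components of $S_j'$ are $\pi_1$-injective in $M$.

Suppose $\mu$ meets $L$. Then some component $T$ of $S_j$ is a meridional torus. The boundary of a compressing disc for $T$ would be null-homotopic in $M$, so it would bound a disc in $S_j'$. That disc contains no copy of $Q$, and hence lies in $T\setminus L$. Thus $T$ is incompressible, which contradicts the hypothesis of the Key Lemma.

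\subsection{Essential laminations disjoint from the link}
It remains to treat the case in which $\mu=\mu'$ is essential in $M$ and misses $L$.

\begin{lemm}\label{product}
The lamination $\mu$ has a neighborhood $U\cong\Sigma\times S^1$ in $N(y)$, disjoint from $L$ and from $\lambda\setminus\mu$, in which $\mu=\nu\times S^1$. Here $\Sigma$ is a compact orientable surface fibered by intervals as a train track neighborhood, and $\nu$ is a measured lamination without closed leaves fully carried by it. The fibers of $U$ are products of these intervals with points of $S^1$.
\end{lemm}

\begin{proof}
We first find a simple closed curve in a leaf that is not null-homotopic in $S^3\setminus L$. Take a component $K_0$ of $K$ containing a component of $L$. It is adjacent to an annulus $A\subset K\cap J$, since the leaves are non-compact.

Suppose both curves of $\partial A$ bound discs in their leaves. The components of $J\cap\partial V$ are non-compact, so the discs lie on the side of $K_0$ and are disjoint. With $A$ they form a sphere. By irreducibility of $V'$, this sphere bounds a ball on the side of $K_0$. The ball contains the incompressible torus around the chosen component of $L$, which is impossible. So one of these curves, $\gamma$, is non-trivial in its leaf, hence in $M$, and hence in $S^3\setminus L$.

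Take a thin vertical annulus $\Omega$ through $\gamma$ that misses $Y$, has boundary off $\mu$, and meets $\mu$ in curves parallel to $\gamma$. Cut all leaves along $\Omega$. No resulting piece has three boundary curves. Otherwise a pair of pants with three homotopically non-trivial boundary curves could be moved into a torus of $S_j$, in the complement of $L$. But some boundary curve of any pair of pants in a torus bounds a disc.

By minimality, each point of $\mu$ lies within a bounded leafwise distance of $\Omega$. So the pieces are compact. They embed in tori with non-trivial boundary curves, and hence they are annuli.

Each piece has a neighborhood in $\mu$ filled by parallel pieces. By compactness, the pieces lie in finitely many disjoint thin blocks, each the product of an annulus and a vertical interval, attached to $\Omega$ at both ends. Let $U$ be the union of these blocks with a thickening of $\Omega$. It is a circle bundle over a surface $\Sigma$ made of one rectangle and finitely many bands. As $S^3$ contains no Klein bottle, $\Sigma$ is orientable and the bundle is trivial. The trivialization can be chosen constant along the vertical intervals.
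\end{proof}

The graph $Y$ meets $U$ in finitely many fibers $t_i\times\{z_i\}$. We may choose the trivialization so that the points $z_i\in S^1$ are distinct. The total measure of these fibers is positive.

Since $\nu$ has no closed leaves, repeated splitting gives train tracks $\tau_j\subset\Sigma$ carrying $\nu$, with a bounded number of branches and with all weights tending to zero. There are finitely many such tracks up to diffeomorphisms of $\Sigma$ that are the identity near $\partial\Sigma$. After passing to a subsequence, $\tau_j=f_j(\tau)$ for a fixed track $\tau$ and such diffeomorphisms $f_j$.

Each arc $t_i$ crosses $\tau$ a fixed number of times. So $f_j(t_i)$ is isotopic, relative to its ends, to an arc whose measure tends to zero. Fix a large $j$. Collapsing the gaps of $\nu$ turns it into a measured foliation of $\Sigma$, in which any arc can be approximated by a staircase. Hence, with an arbitrarily small increase of measure, we can isotope each $f_j(t_i)$ to a concatenation of vertical segments and paths in regular leaves.

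These isotopies take place in the distinct surfaces $\Sigma\times\{z_i\}$. Combined with $f_j\times\mathrm{id}$, they give a diffeomorphism $\varphi$ supported in $U$. The vertical segments of $\varphi(Y)$ have total measure less than $|y|=1$. Choose a sheet in regular leaves that contains all the horizontal paths. We obtain a reduction of type (R3) that has an $\eta$-placement for all small $\eta$. This proves the Key Lemma.\qed

\section{Applications to classification, transversal links and braids}\label{applications}

\subsection{Classification of Legendrian and transversal knots}
Write $S_+$ and $S_-$ for the positive and negative Legendrian stabilizations. We use three known results.
\begin{itemize}
\item Legendrian knots of the same topological type have a common stabilization~\cite{FT}.
\item Transversal push-off identifies transversal types with Legendrian types modulo $S_-$, and it takes $S_+$ to transversal stabilization~\cite{EFM,EH}.
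\item Equivalence of two given Legendrian links is decidable, and so is equivalence of two given transversal links~\cite{DP3}.
\end{itemize}
A knot type is \emph{Legendrian} (respectively, \emph{transversally}) \emph{simple} if its Legendrian (respectively, transversal) representatives are determined by their classical invariants.

\begin{theo}
There is an algorithm that, given a knot with no incompressible meridional torus, finds its non-destabilizable Legendrian types $\Lambda_1,\dots,\Lambda_r$ and a finite set of relations
\begin{equation}\label{relation}
S_+^aS_-^b\Lambda_i=S_+^{a'}S_-^{b'}\Lambda_j
\end{equation}
from which every relation of this form is obtained by stabilizing both sides. These data classify all Legendrian and all transversal representatives of the knot. In particular, Legendrian and transversal simplicity are decidable for small knots.
\end{theo}

\begin{proof}
Corollary~\ref{finiteleg} gives the types $\Lambda_i$, and every Legendrian representative is a stabilization of one of them. Fix $i$ and $j$. The classical invariants determine $a'-a$ and $b'-b$ in~\eqref{relation}. Let $I$ be the set of pairs $(a,b)$ of non-negative integers for which $a',b'\ge0$ and \eqref{relation} holds. This set is non-empty and closed under increasing either coordinate, and membership in it is decidable. We need its minimal elements.

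Find some $(a_0,b_0)\in I$ by search. Any other minimal element has $a<a_0$ or $b<b_0$. For a fixed $a<a_0$, some pair $(a,b)$ belongs to $I$ exactly when $a'\ge0$ and the push-offs of $S_+^a\Lambda_i$ and $S_+^{a'}\Lambda_j$ are equivalent. This is decidable, and if the answer is positive, a search finds the least such $b$. The values $b<b_0$ are treated in the same way after reversing orientations, which exchanges $S_+$ and $S_-$. This yields all minimal elements.

The knot is Legendrian simple exactly when, for all $i$ and $j$, relation~\eqref{relation} holds for the least non-negative exponents allowed by the classical invariants. It is transversally simple exactly when any two of the push-offs of the $\Lambda_i$ become equivalent after the one with larger self-linking number is stabilized to match the other. Both conditions require finitely many comparisons.
\end{proof}

\subsection{Transversal links and braids}
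Following~\cite{DP1}, a \emph{Birman--Menasco class} is a class of braids modulo conjugations and exchange moves. It admits a destabilization if one of its braids does.

\begin{coro}
Let $L$ have no incompressible meridional torus. Then $L$ has finitely many non-destabilizable transversal types. It is also represented by only finitely many Birman--Menasco classes that admit no destabilization, counting all numbers of strands together. In particular, there is a computable number $n(L)$ such that every braid with closure $L$ and more than $n(L)$ strands destabilizes after conjugations and exchange moves.
\end{coro}

\begin{proof}
A transversal link is the push-off of a stabilization of a non-destabilizable Legendrian link. If the transversal link does not destabilize, only negative stabilizations occur. So it is the push-off of one of the finitely many links of Corollary~\ref{finiteleg}.

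By \cite[Section 5.1]{DP1}, every Birman--Menasco class is associated with a rectangular diagram. Cyclic permutations and commutations preserve the class, while a destabilization of the diagram either preserves the class or destabilizes it. Hence a class that admits no destabilization is associated with a non-simplifiable diagram, and Theorem~\ref{mainrect} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ChD} M.~Chernavskikh, I.~Dynnikov, Rectangular diagrams of foliations, arXiv:2508.07732.

\bibitem{CN} W.~Chongchitmate, L.~Ng, An atlas of Legendrian knots, \emph{Exp. Math.} 22 (2013), 26--37.

\bibitem{CGH} V.~Colin, E.~Giroux, K.~Honda, Finitude homotopique et isotopique des structures de contact tendues, \emph{Publ. Math. IH\'ES} 109 (2009), 245--293.

\bibitem{CGLS} M.~Culler, C.~Gordon, J.~Luecke, P.~Shalen, Dehn surgery on knots, \emph{Ann. of Math.} 125 (1987), 237--300.

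\bibitem{Dyn} I.~Dynnikov, Arc-presentations of links: monotonic simplification, \emph{Fund. Math.} 190 (2006), 29--76.

\bibitem{DP1} I.~Dynnikov, M.~Prasolov, Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions, \emph{Trans. Moscow Math. Soc.} (2013), 97--144; arXiv:1206.0898.

\bibitem{DP2} I.~Dynnikov, M.~Prasolov, Rectangular diagrams of surfaces: representability, \emph{Sb. Math.} 208 (2017), 791--841.

\bibitem{DP3} I.~Dynnikov, M.~Prasolov, An algorithm for comparing Legendrian knots, \emph{Int. Math. Res. Not.} (2026), no.~20, rnag230; arXiv:2309.05087.

\bibitem{El} Y.~Eliashberg, Contact 3-manifolds twenty years since J.~Martinet's work, \emph{Ann. Inst. Fourier} 42 (1992), 165--192.

\bibitem{EF} Y.~Eliashberg, M.~Fraser, Topologically trivial Legendrian knots, \emph{J. Symplectic Geom.} 7 (2009), 77--127.

\bibitem{EFM} J.~Epstein, D.~Fuchs, M.~Meyer, Chekanov--Eliashberg invariants and transverse approximations of Legendrian knots, \emph{Pacific J. Math.} 201 (2001), 89--106.

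\bibitem{EH} J.~Etnyre, K.~Honda, Knots and contact geometry I: torus knots and the figure eight knot, \emph{J. Symplectic Geom.} 1 (2001), 63--120.

\bibitem{EH2} J.~Etnyre, K.~Honda, On connected sums and Legendrian knots, \emph{Adv. Math.} 179 (2003), 59--74.

\bibitem{ELT} J.~Etnyre, D.~LaFountain, B.~Tosun, Legendrian and transverse cables of positive torus knots, \emph{Geom. Topol.} 16 (2012), 1639--1689.

\bibitem{ENV} J.~Etnyre, L.~Ng, V.~V\'ertesi, Legendrian and transverse twist knots, \emph{J. Eur. Math. Soc.} 15 (2013), 969--995.

\bibitem{FT} D.~Fuchs, S.~Tabachnikov, Invariants of Legendrian and transverse knots in the standard contact space, \emph{Topology} 36 (1997), 1025--1053.

\bibitem{GO} D.~Gabai, U.~Oertel, Essential laminations in 3-manifolds, \emph{Ann. of Math.} 130 (1989), 41--73.

\bibitem{Gi} E.~Giroux, Convexit\'e en topologie de contact, \emph{Comment. Math. Helv.} 66 (1991), 637--677.

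\bibitem{HT} A.~Hatcher, W.~Thurston, Incompressible surfaces in 2-bridge knot complements, \emph{Invent. Math.} 79 (1985), 225--246.

\bibitem{Hof} A.~Hoffman, On approximate solutions of systems of linear inequalities, \emph{J. Res. Nat. Bur. Standards} 49 (1952), 263--265.

\bibitem{Ho} K.~Honda, On the classification of tight contact structures I, \emph{Geom. Topol.} 4 (2000), 309--368.

\bibitem{HK} C.-S.~Hsueh, M.~Kegel, Monotone simplification of grid diagrams, arXiv:2612.09626.

\bibitem{Li} T.~Li, Heegaard surfaces and measured laminations, II: non-Haken 3-manifolds, \emph{J. Amer. Math. Soc.} 19 (2006), 625--657.

\bibitem{Ma} S.~Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, 2nd ed., Springer, 2007.

\bibitem{MS} J.~Morgan, P.~Shalen, Degenerations of hyperbolic structures, II: measured laminations in 3-manifolds, \emph{Ann. of Math.} 127 (1988), 403--456.

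\bibitem{Oe} U.~Oertel, Closed incompressible surfaces in complements of star links, \emph{Pacific J. Math.} 111 (1984), 209--230.

\end{thebibliography}

\end{document}
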